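\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\eps{\varepsilon}
\newcommand\la{\lambda}
\newcommand\one{{\bf 1}}
\newcommand\Po{\operatorname{Po}}
\renewcommand\Pr{\mathbb{P}}

\begin{document}
\title{Large regular graphs with no internal partition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An {\em internal partition} of a graph is a division of its vertices into two
non-empty parts such that every vertex has at least half of its neighbours in its
own part. In 2009, DeVos asked whether, for each $d$, all but finitely many
$d$-regular graphs have an internal partition, and Ban and Linial conjectured that
they do. We disprove this conjecture for every sufficiently large $d$, odd or even.
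The parts of an internal partition are two disjoint cores. We pass to a robust
fixed-point problem on vertex types. We then construct arbitrarily large systems of
types, all realizable with the same degree, for which this problem has only the
trivial solutions.
\end{abstract}

\section{Introduction}

An {\em internal} (or {\em friendly}) {\em partition} of a graph $G$ is a
partition of $V(G)$ into two non-empty sets such that each vertex has at least as
many neighbours in its own set as in the other. If $G$ is $d$-regular, the
condition says that each part induces a graph equal to its own $k$-core, where
$k=\lceil d/2\rceil$. Not every regular graph has such a partition: $K_{d+1}$ has
none, and nor does $K_{d,d}$ when $d$ is odd. On the other hand, a theorem of
Stiebitz~\cite{Stiebitz} shows that one can always come within one neighbour of
what is required at each vertex.

DeVos~\cite{DeVos} asked whether, for every $d$, there are only finitely many
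$d$-regular graphs with no internal partition. The assertion that this is so,
conjectured by Ban and Linial~\cite{BL}, is known as the {\em internal partition
conjecture}. It was proved for $d=3,4$ by Shafique and Dutton~\cite{SD}, and for
$d=6$ in~\cite{BL}; for partial results when $d=5$, see~\cite{BNP}.

There is a good deal of evidence for the conjecture in higher degrees. A regular
graph has an internal partition if it is triangle-free and of even degree
(Kaneko~\cite{Kaneko}), or if it has degree at least $3$ and no $4$-cycle (Ma and
Yang~\cite{MY}, extending Diwan~\cite{Diwan}). Linial and Louis~\cite{LL} showed
that almost all regular graphs of a given even degree have one. For arbitrary
graphs of bounded degree, Anastos, Cooley, Kang and Kwan~\cite{ACKK} found
balanced partitions in which only $o(n)$ of the $n$ vertices violate the
condition. To our knowledge, the conjecture itself has not been decided for $d=5$
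or for any $d\ge 7$.

Here we show that it is false for all large $d$: there is a $d_0$ such that, for
every $d\ge d_0$, infinitely many $d$-regular graphs have no internal partition.

Our argument has a parallel in the work of Riordan~\cite{Riordan} on cores in random graphs
whose vertices have types. If a vertex of type $i$ has on average $a_{ij}$
neighbours of type $j$, then, away from discontinuities, the size of the $k$-core
is determined by the largest solution of
\[
 \beta_i=\Pr\Bigl(\Po\bigl(\textstyle\sum_j a_{ij}\beta_j\bigr)\ge k-1\Bigr).
\]
The difficulty is that such an equation describes most vertices, while a core
imposes a condition at every vertex. Riordan overcomes this by making each step of
a recursion robust, so that errors shrink instead of accumulating, until no
exceptional vertex is left. We too use robust steps, but for the opposite purpose,
choosing the types so that two disjoint cores cannot exist. No result
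of~\cite{Riordan} is needed. Since we must treat all partitions at once, a
discrepancy estimate takes the place of the coupling with a branching process.

When $k$ is large, the right-hand side above is close to a step function. So give
the two parts the signs $\pm1$, and let $x_i$ be the average sign in type $i$. We
should then expect $x_i$ to be the sign of $\sum_j a_{ij}x_j$, unless this sum is
nearly zero. The vector $x=0$ always satisfies this rule. The only thing we have
to set against it is that a clique of vertices with a common closed neighbourhood
cannot be split. Such a clique has bounded size, and we have to make its effect
felt throughout an arbitrarily large graph. The number of types must therefore
tend to infinity, while the error at each type, which depends on $d$, stays fixed.
This is why robustness is essential.

In outline, the construction is as follows. There is a chain of {\em blocks} of
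geometrically increasing size, each consisting of five almost identical types. A
unanimous block imposes its sign on everything below it. If the top block is not
unanimous, then, thanks to a clique at the bottom of the chain, some divided block
has a unanimous part of the chain just below it. This exerts a slight, uneven pull
on the five types, which sorts them into negative types followed by positive ones.
The weights are tuned so that the division falls almost exactly between two
particular types. From this pair hangs a {\em ladder} of smaller and smaller
pairs, ending in another clique. That clique has to choose a sign; its choice
travels up the ladder and tips the divided block, giving a contradiction.

In Section~\ref{sec_types} we state the result and reduce it to a problem about
types. That problem is solved in Section~\ref{sec_net}.

\section{From types to vertices}\label{sec_types}

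All graphs are finite and simple. For sets $X$, $Y$ of vertices, not necessarily
disjoint, $e(X,Y)$ denotes the number of ordered pairs $(v,v')\in X\times Y$ such
that $vv'$ is an edge. Our aim is the following result.

\begin{theorem}\label{t1}
There is a constant $d_0$ such that, for every $d\ge d_0$, there are $d$-regular
graphs of arbitrarily large order with no internal partition.
\end{theorem}

A {\em network} is a finite set $I$ of {\em types}, some of which are designated
{\em rigid}, together with weights $w_{ij}=w_{ji}\ge0$ for $i,j\in I$. We call $j$
a {\em neighbour} of $i$ if $w_{ij}>0$; a type may be its own neighbour. The
{\em mass} of $i$ is $W_i=\sum_j w_{ij}$, which we assume to be positive. Set
\[
 p_{ij}=\frac{w_{ij}}{W_iW_j}.
\]
In the corresponding graph there will be about $dW_i$ vertices of type $i$, and
the edge density between types $i$ and $j$ will be about $p_{ij}$.

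A {\em state} is a function $x:I\to[-1,1]$ taking the value $1$ or $-1$ at every
rigid type. Its {\em field} at $i$ is $H_x(i)=\sum_j w_{ij}x(j)$. The state is
{\em $\eps$-stable} if, for every $i$,
\[
 H_x(i)>\eps W_i\ \Longrightarrow\ x(i)=1,
 \qquad
 H_x(i)<-\eps W_i\ \Longrightarrow\ x(i)=-1.
\]
The constant states $\one$ and $-\one$ are $\eps$-stable, and if $x$ is
$\eps$-stable then so is $-x$.

For a positive integer $K$, a network is {\em $K$-admissible} if the following
hold.
\begin{itemize}
\item[(A1)] All the numbers $W_i$ and $w_{ij}/W_i$ are integer multiples of $1/K$.
\item[(A2)] We have $p_{ij}\le1$ for all $i,j$, and $p_{ii}\le 1/4$ if $i$ is not
rigid.
\item[(A3)] If $i$ is rigid, then its only rigid neighbour is $i$ itself, and
$p_{ij}=1$ for every neighbour $j$ of $i$, including $j=i$.
\item[(A4)] Every non-rigid type has a non-rigid neighbour.
\end{itemize}
By (A1), each type has mass at least $1/K$ and at most $K$ neighbours, and
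$W_j\le Kw_{ij}\le KW_i$ whenever $i$ and $j$ are neighbours. By (A3), the masses
of the neighbours of a rigid type sum to $1$.

We shall use one standard inequality. If $R$ is a sum of independent
hypergeometric random variables and $R$ has mean $\nu>0$, then for $\tau>0$,
\begin{equation}\label{tail}
 \Pr(|R-\nu|\ge\tau)\le 2(1+\tau/\nu)^{-\tau/2}.
\end{equation}
Indeed, by Hoeffding~\cite[Theorem 4]{Hoeffding}, the moment generating function
of a hypergeometric variable is at most that of the corresponding binomial. Hence
that of $R$ is at most that of $\Po(\nu)$, and the probability is at most
$2e^{-\nu\varphi(\tau/\nu)}$, where
$\varphi(s)=(1+s)\log(1+s)-s\ge\frac s2\log(1+s)$.

Our first lemma turns a network into a regular graph. The graph is built from
random lifts, in the sense of Amit and Linial~\cite{AL}.

\begin{lemma}\label{l_graph}
Let $K\ge1$ and $L\ge100K$ be integers, and let $d$ be sufficiently large in terms
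of $K$ and $L$. For every $K$-admissible network there is a $d$-regular graph $G$
whose vertex set is the disjoint union of sets $V_i$, $i\in I$, with
$|V_i|\ge dW_i/2$, and which has the following properties.
\begin{itemize}
\item[{\rm(i)}] If $i$ and $j$ are neighbours, then $|V_j|\le2K|V_i|$ and
$\bigl|p_{ij}|V_j|-dw_{ij}/W_i\bigr|\le2KL$.
\item[{\rm(ii)}] If $i\ne j$ are not neighbours, then no edge joins $V_i$ to $V_j$.
\item[{\rm(iii)}] If $i$ is rigid, then all vertices of $V_i$ have the same closed
neighbourhood.
\item[{\rm(iv)}] For all $i,j$ and all $X\subset V_i$ and $Y\subset V_j$,
\[
 \bigl|e(X,Y)-p_{ij}|X||Y|\bigr|\le \frac{6d}{L}\bigl(|X|+|Y|\bigr).
\]
\end{itemize}
\end{lemma}

Note that how large $d$ must be does not depend on the number of types.

\begin{proof}
Let $D$ be the largest multiple of $2KL$ not exceeding $d$. If $i$ is not rigid,
take $|V_i|=DW_i$, an even integer. If $i$ is rigid, take $|V_i|=DW_i+d+1-D$. Then
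(i) holds.

For each rigid $i$, join every vertex of $V_i$ to all other vertices whose type is
a neighbour of $i$. The vertices of $V_i$ then have a common closed neighbourhood,
of size $D+(d+1-D)=d+1$. We shall add no further edges at these vertices, so (iii)
holds, as does (iv) whenever $i$ or $j$ is rigid.

Next, consider an unordered pair $i$, $j$ of non-rigid neighbours, possibly equal.
Write
\[
 \Bigl(1-\frac1L\Bigr)p_{ij}=\frac{(L-1)Kw_{ij}/W_i}{LKW_j}=\frac as
\]
in lowest terms. Then $a\le\min\{s,KL\}$, and $s$ divides $|V_j|$ and, by
symmetry, $|V_i|$. Divide $V_i$ and $V_j$ into groups of size $s$. For each
unordered pair of distinct groups, one in $V_i$ and one in $V_j$, label both groups
bijectively by $\mathbb Z_s$, uniformly at random and independently of all other
choices. Join a vertex of the first group to a vertex of the second if the
difference of their labels lies in $\{0,\ldots,a-1\}$. Each vertex of $V_i$
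receives exactly $(1-1/L)Dw_{ij}/W_i$ neighbours in $V_j$, or $a$ fewer if $i=j$.

For a fixed difference of labels, the edges between the various pairs of groups
form independent uniformly random perfect matchings. Split $e(X,Y)$ according to
this difference and, if $i=j$, according to which of the two vertices lies in the
earlier group. This expresses $e(X,Y)$ as a sum of at most $2a$ terms $R(X,Y)$,
each a sum of independent hypergeometric variables.

Let $N=\max\{|V_i|,|V_j|\}$, so $1/s\le p_{ij}\le d/N$. Put $\eta=1/(KL^2)$.
Suppose that $|X|+|Y|=q\ge1$, and set $\xi=2N/q\ge1$. Each $R(X,Y)$ has mean at
most $|X||Y|/s\le dq/\xi$, and there are at most
$\binom{2N}{q}\le(e\xi)^q$ choices for $(X,Y)$. By \eqref{tail}, the probability
that, for some such choice, one of the terms differs from its mean by more than
$\eta dq$ is at most
\[
 4a\bigl(e\xi(1+\eta\xi)^{-\eta d/2}\bigr)^q
 \le 4KL\Bigl(\frac e\eta(1+\eta)^{1-\eta d/2}\Bigr)^q .
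\]
For large $d$, the sum over $q\ge1$ is less than $1$. Treating each pair $i$, $j$
separately, we may therefore fix the labels so that every $e(X,Y)$ is within
$2a\eta dq\le2dq/L$ of its mean. This mean differs from $p_{ij}|X||Y|$ by at most
$(d/L+a)|X|\le 2dq/L$.

At this stage, all vertices of a non-rigid type $i$ have the same degree. This
degree is at least $(1-1/L)D-KL\ge d-2d/L$. By (A1) and (A4), it is at most
$D-D/(KL)+2K^2L\le d$. We raise it to $d$ by adding perfect matchings inside
$V_i$, one at a time. Throughout, degrees inside $V_i$ are at most
$|V_i|/4+2d/L\le|V_i|/2-1$, so the next matching exists by Dirac's theorem applied
to the complement. The matchings change $e(X,Y)$ by at most $2d|X|/L$, so (iv)
holds. Finally, (ii) is clear.
\end{proof}

An internal partition of this graph gives a stable state. The next lemma also
shows that a constant state leaves no room for exceptional vertices.

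\begin{lemma}\label{l_transfer}
Let $K\ge1$ and $0<\eps\le1/4$, set $L=\lceil1000K^2/\eps^2\rceil$, and let $d$ be
sufficiently large in terms of $K$ and $\eps$. If a $K$-admissible network has no
$\eps$-stable state other than $\pm\one$, then the graph given by
Lemma~\ref{l_graph} has no internal partition.
\end{lemma}

\begin{proof}
Suppose that $V^+\cup V^-$ is an internal partition. Write
$V_i^\pm=V_i\cap V^\pm$, and set
\[
 \bar x(i)=\frac{|V_i^+|-|V_i^-|}{|V_i|},\qquad \delta=\frac6L .
\]
Each vertex lies in the part containing a strict majority of its closed
neighbourhood. By (iii), $\bar x(i)=\pm1$ for rigid $i$, so $\bar x$ is a state.

Suppose that $H_{\bar x}(i)>\eps W_i/2$. By (i), we have
\[
 \sum_j p_{ij}|V_j|\bar x(j)\ge \eps d/2-2K^2L\ge\eps d/4.
\]
No vertex of $X=V_i^-$ has more neighbours in $V^+$ than in $V^-$. Apply (iv) to
$X$ and $V_j^\pm$, for $j=i$ and for each neighbour $j$ of $i$. Using (i) and (ii),
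we obtain
\[
 0\ge e(X,V^+)-e(X,V^-)\ge \frac{\eps d}{4}|X|-(K+1)(2K+2)\delta d|V_i|.
\]
Thus $|V_i^-|\le(32K^2\delta/\eps)|V_i|\le\eps|V_i|/4$, i.e.,
$\bar x(i)\ge1-\eps/2$. The corresponding statement with the signs reversed holds
too.

Form $x$ from $\bar x$ by rounding to $\pm1$ every value within $\eps/2$ of
$\pm1$. This changes the field at $i$ by at most $\eps W_i/2$, so $x$ is
$\eps$-stable. Hence, without loss of generality, $x=\one$. In other words,
$|V_j^-|\le\eps|V_j|/4$ for every $j$. Since $\sum_jp_{ij}|V_j|\le2d$, another
application of (ii) and (iv) gives
\[
 e(V^-,V^-)\le\Bigl(\frac\eps2+2(K+1)\delta\Bigr)d|V^-|\le\frac d4|V^-|.
\]
But $e(V^-,V^-)\ge d|V^-|/2$. So $V^-$ is empty, a contradiction.
\end{proof}

\section{Networks with only two stable states}\label{sec_net}

By Lemmas~\ref{l_graph} and~\ref{l_transfer}, Theorem~\ref{t1} follows from the
result below, which will occupy us for most of this section.

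\begin{theorem}\label{t2}
Let $\eps=10^{-20}$. There is a $K$ for which there are $K$-admissible networks of
arbitrarily large total mass whose only $\eps$-stable states are $\pm\one$.
\end{theorem}

\subsection{The construction}

Fix $m\ge2$. We write $w(i,j)$ for $w_{ij}$; all weights not mentioned below are
zero. For $1\le\ell\le m$, set
\[
 M_\ell=10^{2\ell+7},\qquad
 u_\ell=\begin{cases}10^{-3}&\text{if }\ell=1,\\
 10^{-5}M_\ell&\text{if }\ell\ge2,\end{cases}
 \qquad f_\ell=4M_\ell-7u_\ell.
\]
The network has types $Z_0,\ldots,Z_m$ and $C_0,\ldots,C_m$. For each
$1\le\ell\le m$ it also has five types $T_{\ell,0},\ldots,T_{\ell,4}$, which form
{\em block $\ell$}. When $\ell$ is clear from the context we write simply $M$,
$u$, $f$ and $T_j$. Put
\[
 (\mu_0,\ldots,\mu_4)=(2+4u/M,\,1,\,1,\,1,\,1),\qquad
 (b_0,\ldots,b_4)=(0,\,3,\,5,\,10,\,12),
\]
so $6\le\sum_j\mu_j\le6.1$ and $\sum_jb_j=30$. For $1\le\ell\le m$ and
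$0\le j,j'\le4$, let
\begin{align*}
 w(T_j,T_{j'})&=\mu_j\mu_{j'}M, & w(T_j,Z_{\ell-1})&=b_ju,\\
 w(T_j,Z_\ell)&=\mu_jf, & w(T_j,Z_{\ell+1})&=11\mu_jM\quad(\ell<m),\\
 w(Z_\ell,C_\ell)&=20M.
\end{align*}
At the bottom of the chain, the type $C_0$ is rigid, and
\[
 w(C_0,C_0)=0.01,\qquad w(C_0,Z_0)=0.09,\qquad w(Z_0,Z_1)=0.78.
\]

To each block $\ell$ we attach two {\em ladders}. A ladder has a pair $(B,A)$ of
{\em hosts} in the block; these are $(T_1,T_2)$ for the first ladder and
$(T_3,T_4)$ for the second. Each ladder consists of new types $A_t$, $B_t$, $P_t$,
$N_t$ for $1\le t\le\ell$, and one new rigid type $F$. We use the conventions
\[
 A_{\ell+1}=P_{\ell+1}=A,\qquad B_{\ell+1}=N_{\ell+1}=B.
\]
Let $\gamma=10^{-16}$ if $\ell=1$, and $\gamma=2/203$ otherwise. Set
\[
 \la_t=100^{t-1}\,\frac{\gamma(1-\gamma)}{4}\quad(1\le t\le\ell),
 \qquad \la_{\ell+1}=u_\ell.
\]
For $1\le t\le\ell$, join each of $A_t$, $B_t$ to each of $A_{t+1}$, $B_{t+1}$
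with weight $\la_{t+1}$, and let
\[
 w(P_t,A_t)=w(N_t,B_t)=\la_t,\qquad w(P_t,P_{t+1})=w(N_t,N_{t+1})=5\la_t.
\]
At the foot of the ladder, let
\[
 w(F,F)=\gamma^2,\qquad w(F,A_1)=w(F,B_1)=2\la_1.
\]
Finally, if $\ell=1$, join each of $A_1$ and $B_1$ to $Z_2$ with weight
$(1-\gamma)/2-2\la_2-3\la_1$, a number in $(0,1/2)$. This completes the
construction. The only rigid types are $C_0$ and the feet $F$ of the ladders.

We record two estimates. In a ladder attached to block $\ell$,
\begin{equation}\label{small}
 \la_\ell\le\frac{u^2}{10M}\le10^{-6}u.
\end{equation}
Indeed, the middle term is $10^{-16}$ if $\ell=1$, and $100^{\ell-2}$ otherwise.
In particular, $\la_{t+1}\ge100\la_t$ for all $t\le\ell$. Secondly, for
$\ell\ge1$, the total weight from $Z_\ell$ to types other than $C_\ell$ and those
of block $\ell$ is at most
\begin{equation}\label{rest}
 11\cdot6.1\cdot\frac{M_\ell}{100}+30\cdot\frac{M_\ell}{1000}+2\le M_\ell.
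\end{equation}
Here the three terms account for block $\ell-1$, block $\ell+1$, and the few small
weights at $Z_1$ and $Z_2$.

\begin{lemma}\label{l_adm}
There is a $K$, independent of $m$, such that the network is $K$-admissible.
\end{lemma}

\begin{proof}
All weights are rational. For $\ell\ge2$, the numbers $M_\ell$, $u_\ell$ and
$f_\ell$ are fixed multiples of $100^\ell$, each $\la_t$ with $t\le\ell$ is a
fixed multiple of $100^t$, and $\mu_0$ and $\gamma$ are constant. Hence the list of
positive weights at any type is obtained from one of finitely many lists,
independent of $m$, by multiplying by a non-negative power of $100$. This
gives~(A1).

In every ladder, $F$ has mass $\gamma^2+4\la_1=\gamma$, while $A_1$ and $B_1$ have
mass $(1-\gamma)/2$. For $\ell=1$ the last statement holds by construction, and
for $\ell\ge2$ the mass is $2\la_2+3\la_1=203\la_1=(1-\gamma)/2$. The masses of
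$C_0$ and $Z_0$ are $0.1$ and $0.9$. Condition (A3) follows, and (A4) is clear.

Since $p_{ij}\le1/\max\{W_i,W_j\}$, to check that $p_{ij}\le 1$ we need only
consider neighbours that both have mass less than $1$. The types of mass less than
$1$ are $C_0$, $Z_0$, and the types $F$, $A_1$, $B_1$, $P_1$, $N_1$ of the ladders.
(For $\ell\ge2$, the mass of $P_2$ or $N_2$ is at least $6\la_2>1$.) The only pairs
not covered by (A3) are $(P_1,A_1)$ and $(N_1,B_1)$, where
$p_{ij}=1/(3(1-\gamma))<1$. Finally, the non-rigid types with $w_{ii}>0$ lie in
blocks, and have mass greater than $4$. Thus (A2) holds.
\end{proof}

From now on, $\eps=10^{-20}$ and $x$ is an $\eps$-stable state. Set
\[
 z_\ell=\begin{cases}0&\text{if }|x(Z_\ell)|\le\eps,\\
 x(Z_\ell)&\text{otherwise,}\end{cases}
 \qquad\text{and}\qquad z_{m+1}=0.
\]
Let $h(i)$ be the field at $i$ calculated with each $x(Z_\ell)$ replaced by
$z_\ell$. Since $|h(i)-H_x(i)|\le\eps W_i$, we have
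\begin{equation}\label{rule}
 h(i)>2\eps W_i\ \Longrightarrow\ x(i)=1,
 \qquad
 h(i)<-2\eps W_i\ \Longrightarrow\ x(i)=-1.
\end{equation}
A type in block $\ell$ has mass at most $50M_\ell\le 5\cdot10^{13}u_\ell$, and each
of $A_t$, $B_t$, $P_t$, $N_t$ with $t\le\ell$ has mass at most
$2\cdot10^{16}\la_t$. So
\begin{equation}\label{slack}
 2\eps W_i\le\begin{cases}u_\ell/100&\text{if $i$ is in block $\ell$},\\
 \la_t/100&\text{if }i\in\{A_t,B_t,P_t,N_t\},\ t\le\ell.\end{cases}
\end{equation}
We shall use \eqref{rule} and \eqref{slack} without further comment. The
conclusions in \eqref{rule} are exact, which is what prevents errors from building
up along the chain or along a ladder.

\subsection{The ladders}

Fix a ladder attached to block $\ell$, and write
\[
 y_0=x(F),\qquad y_t=\frac{x(A_t)+x(B_t)}2\quad(1\le t\le\ell+1).
\]
Thus $y_{\ell+1}$ is the average value of the hosts, and $y_\ell$ measures the pull
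that the ladder exerts on them. When the hosts disagree, the types $P_t$ and $N_t$
carry their two signs down the ladder, and hold each $y_t$ at $0$ unless it is
pushed hard enough. The rigid type $F$ always supplies such a push.

\begin{lemma}\label{l_ladder}
Suppose that $z_{\ell+1}=0$, $x(A)\ge1/2$ and $x(B)\le-1/2$.
\begin{itemize}
\item[{\rm(a)}] If $y_{\ell+1}\ge u/(5M)$, then $y_\ell=1$.
\item[{\rm(b)}] If $y_{\ell+1}\ge0$ and $y_\ell\ge1/10$, then $y_\ell=1$.
\item[{\rm(c)}] If $y_{\ell+1}=0$, then $y_\ell=\pm1$.
\end{itemize}
Statements {\rm(a)} and {\rm(b)} also hold with every $y_t$ replaced by $-y_t$.
\end{lemma}

\begin{proof}
If $x(P_{t+1})\ge1/2$, then
\begin{equation}\label{wire}
 h(P_t)\ge\Bigl(\frac52-1-\frac1{20}\Bigr)\la_t>\la_t,
\end{equation}
so $x(P_t)=1$. By downward induction, $x(P_t)=1$ and, similarly, $x(N_t)=-1$ for
all $1\le t\le\ell$. If $\ell=1$ then $z_2=0$, so the weights to $Z_2$ contribute
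nothing. Hence, for $1\le t\le\ell$,
\[
 h(A_t)=\la_t(g_t+1),\quad h(B_t)=\la_t(g_t-1),\quad\text{where}\quad
 g_t=2y_{t-1}+\frac{2\la_{t+1}}{\la_t}\,y_{t+1}.
\]
Noting that $y_t>0$ implies $x(B_t)>-1$, we obtain
\begin{equation}\label{rung}
 g_t\ge1.1\ \Longrightarrow\ y_t=1,\qquad
 y_t>0\ \Longrightarrow\ g_t\ge0.9.
\end{equation}
Also, $h(F)=\gamma(1-\gamma)y_1+\gamma^2y_0$, and $\gamma<1/100$, so
\begin{equation}\label{foot}
 y_1\ge1/10\ \Longrightarrow\ y_0=1.
\end{equation}
Both \eqref{rung} and \eqref{foot} remain true when the signs of all the $y_t$ and
$g_t$ are reversed. The last sentence of the lemma will therefore follow by
symmetry.

Under the assumption of (a), \eqref{small} gives $g_\ell\ge-2+4=2$, so $y_\ell=1$.

We claim next that, for $1\le t\le\ell$,
\begin{equation}\label{round}
 y_{t+1}\ge0\ \text{ and }\ y_t\ge1/10\quad\Longrightarrow\quad y_t=1.
\end{equation}
Indeed, these assumptions imply that $y_{t-1}=1$: this is \eqref{foot} if $t=1$,
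and otherwise $g_{t-1}\ge-2+20$. Hence $g_t\ge2$, so $y_t=1$. The case $t=\ell$
is~(b).

For (c), let $t\le\ell$ be maximal with $y_t\ne0$. There is such a $t$, since $F$
is rigid. We may assume that $y_t>0$. If $t=0$, then $y_t=1$. If $t\ge1$, then
$y_{t+1}=0$ and \eqref{rung} give $y_{t-1}\ge0.45$. So $y_{t-1}=1$, by rigidity if
$t=1$ and by \eqref{round} otherwise. Then $g_t=2$, and again $y_t=1$. If $t<\ell$,
then $y_{t+2}=0$, so $g_{t+1}=2$ and $y_{t+1}=1$, contradicting the choice of $t$.
Thus $t=\ell$, as required.
\end{proof}

\subsection{The chain of blocks}

Call a block {\em positive} if $x=1$ on all five of its types, {\em negative} if
$x=-1$ on all five, and {\em divided} otherwise. For block $\ell$, set
\[
 S=\sum_{j=0}^4\mu_jx(T_j),\qquad \phi=MS+fz_\ell+11Mz_{\ell+1}.
\]
Then
\begin{equation}\label{block}
 h(T_j)=\mu_j\phi+b_juz_{\ell-1}+r_j,
\end{equation}
where $r_0=0$ and, for $j\ge1$, $r_j$ is the contribution of the ladder of which
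$T_j$ is a host. By \eqref{small},
\begin{equation}\label{pull}
 |r_j-2uy_\ell|\le5\la_\ell\le u/100,
\end{equation}
where $y_\ell$ refers to that ladder. In particular,
$|h(T_j)-\mu_j\phi|\le14.01u$. So the block is positive if $\phi>15u$, and negative
if $\phi<-15u$. Also, by \eqref{rest},
\begin{equation}\label{relay}
 \bigl|h(Z_\ell)-fS-20Mx(C_\ell)\bigr|\le M.
\end{equation}
Since $Z_\ell$ has mass at most $50M$, a field of size $M$ is more than enough to
determine its value.

We first check that unanimity spreads downwards.

\begin{lemma}\label{l_down}
Let $1\le\ell\le m$. If block $\ell$ is positive, then $z_\ell=1$. If $z_\ell=1$,
then $z_{\ell-1}=1$. If block $m$ is positive, then $x=\one$.
\end{lemma}

\begin{proof}
If block $\ell$ is positive, then $fS\ge23M$. By \eqref{relay},
$h(Z_\ell)\ge2M$, so $z_\ell=1$.

Suppose that $z_\ell=1$. If $\ell\ge2$, then for block $\ell-1$ we have
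$\phi\ge(11-6.1-4)M_{\ell-1}>15u_{\ell-1}$. So that block is positive, and
$z_{\ell-1}=1$. If $\ell=1$, then $h(Z_0)\ge0.78-0.12$, so $z_0=1$.

Now suppose that block $m$ is positive. By the above, every block is positive and
$x(Z_\ell)=1$ for $0\le\ell\le m$. It follows that $x(C_\ell)=1$ for
$0\le\ell\le m$. In each ladder, \eqref{wire} and its analogue for $N_t$ give
$x(P_t)=x(N_t)=1$ for all $t$. If $y_{t+1}=1$, then $h(A_t)$ and $h(B_t)$ are at
least $2\la_{t+1}-3\la_t$, so $y_t=1$. Finally, $y_1=1$ implies $x(F)=1$.
\end{proof}

The purpose of $C_\ell$ is to prevent $Z_\ell$ from taking intermediate values.

\begin{lemma}\label{l_relay}
If $z_{\ell+1}=0$ and block $\ell$ is divided, then $z_\ell\in\{-1,0,1\}$.
\end{lemma}

\begin{proof}
Since $|\phi|\le15u$, we have $|S|\le(f+15u)/M\le4.1$, so $f|S|\le16.4M$. If
$z_\ell>0$, then $x(Z_\ell)>\eps$. As $Z_\ell$ is the only neighbour of $C_\ell$,
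stability gives $x(C_\ell)=1$. Then $h(Z_\ell)\ge2.6M$ by \eqref{relay}, so
$z_\ell=1$. The case $z_\ell<0$ is symmetric.
\end{proof}

The next lemma is the heart of the argument: it carries unanimity upwards, from a
smaller part of the network to a larger one.

\begin{lemma}\label{l_up}
If $z_{\ell-1}=1$, $z_\ell\in\{0,1\}$ and $z_{\ell+1}=0$, then block $\ell$ is not
divided.
\end{lemma}

\begin{proof}
Suppose that it is divided, so $|\phi|\le15u$. We first show that, for
$0\le j\le3$,
\begin{equation}\label{sorted}
 x(T_j)>-1\ \Longrightarrow\ x(T_{j+1})=1.
\end{equation}
If $x(T_j)>-1$, then $h(T_j)\ge-u/100$. For $j=0$ this gives $\phi\ge-u/100$, so
$h(T_1)\ge(3-2-0.02)u$ by \eqref{block} and \eqref{pull}. For $j=1$ and $j=3$, the
types $T_j$ and $T_{j+1}$ are hosts of the same ladder, so
$h(T_{j+1})-h(T_j)\ge(2-0.02)u$. For $j=2$, this difference is at least
$(5-4-0.02)u$. In each case $h(T_{j+1})>u/2$, proving \eqref{sorted}.

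Thus the vector $v=(x(T_0),\ldots,x(T_4))$ has the form
$(-1,\ldots,-1,*,1,\ldots,1)$. Any two vectors of this form are comparable in the
coordinatewise order. Define another such vector $v^*$, and choose a ladder by
specifying its hosts, as follows:
\[
 \begin{array}{c|c|c|c}
 z_\ell & v^* & (B,A) & \phi^*\\ \hline
 0 & (-1,-1,1,1,1) & (T_1,T_2) & -4u\\
 1 & (-1,-1,-1,-1,1) & (T_3,T_4) & -11u
 \end{array}
\]
Here $\phi^*$ is the value that $\phi$ would take if $v$ were $v^*$. Indeed,
$M(2-\mu_0)=-4u$ and $M(-2-\mu_0)+f=-11u$; this is the reason for our choice of
$\mu_0$ and $f$.

As $v$ and $v^*$ are comparable and every $\mu_j\ge1$,
\[
 \sum_j|v_j-v_j^*|\le\frac{|\phi-\phi^*|}{M}\le\frac{26u}{M}<\frac12.
\]
So $x(A)\ge1/2$ and $x(B)\le-1/2$, and Lemma~\ref{l_ladder} applies to the chosen
ladder. Moreover, by \eqref{sorted}, $v$ agrees with $v^*$ except possibly at the
hosts, so $\phi=\phi^*+2My_{\ell+1}$. Set
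\[
 \Gamma=2My_{\ell+1}+2uy_\ell.
\]
In either row of the table, $\phi^*+b_ju$ equals $u$ at $A$ and $-u$ at $B$. Hence
\eqref{block} and \eqref{pull} give
\[
 |h(A)-(\Gamma+u)|\le u/100,\qquad |h(B)-(\Gamma-u)|\le u/100.
\]
Since $x(A)>-1$ and $x(B)<1$, it follows that
\begin{equation}\label{last}
 |\Gamma|\le1.02u.
\end{equation}

If $y_{\ell+1}=0$, then $|\Gamma|=2u$ by Lemma~\ref{l_ladder}(c), contradicting
\eqref{last}. If $y_{\ell+1}>0$, then $x(B)>-1$, so $\Gamma\ge0.98u$. Hence either
$y_{\ell+1}\ge u/(5M)$ or $y_\ell\ge1/10$. By part (a) or (b) of
Lemma~\ref{l_ladder}, $y_\ell=1$, so $\Gamma\ge2u$, again contradicting
\eqref{last}. Finally, if $y_{\ell+1}<0$, then $x(A)<1$, so $\Gamma\le-0.98u$, and
the same argument with the signs reversed gives $\Gamma\le-2u$.
\end{proof}

It remains only to put the pieces together.

\begin{proof}[Proof of Theorem~\ref{t2}]
By Lemma~\ref{l_adm}, our networks are $K$-admissible for a fixed $K$, and their
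total mass tends to infinity with $m$. Let $x$ be $\eps$-stable. By
Lemma~\ref{l_down}, applied to $x$ or to $-x$, it suffices to show that block $m$
is not divided.

Suppose that it is. Since $z_{m+1}=0$, there is a least $\ell\ge1$ such that block
$\ell$ is divided and $z_{\ell+1}=0$. By Lemma~\ref{l_relay},
$z_\ell\in\{-1,0,1\}$.

If $z_\ell=\pm1$, then $z_{\ell-1}=z_\ell$ by Lemma~\ref{l_down}. If $z_\ell=0$ and
$\ell\ge2$, then block $\ell-1$ is not divided, by the choice of $\ell$, so
$z_{\ell-1}=\pm1$ by the same lemma. If $z_\ell=0$ and $\ell=1$, then
\[
 |h(Z_0)-0.09\,x(C_0)|\le30u_1=0.03.
\]
Since $C_0$ is rigid, this gives $z_0=x(C_0)=\pm1$.

In every case, replacing $x$ by $-x$ if necessary, we have $z_{\ell-1}=1$,
$z_\ell\in\{0,1\}$ and $z_{\ell+1}=0$. This contradicts Lemma~\ref{l_up}.
\end{proof}

This also completes the proof of Theorem~\ref{t1}. The conclusion can be restated
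in terms of cores, or of majority dynamics.

\begin{corollary}\label{cor1}
For every $d\ge d_0$ there are arbitrarily large $d$-regular graphs with both of
the following properties. Any two non-empty subgraphs of minimum degree at least
$d/2$ share a vertex. From any colouring of the vertices with two colours, if we
repeatedly recolour a vertex that disagrees with more than half of its neighbours,
then, whatever choices are made, the process ends with all vertices the same
colour.
\end{corollary}

\begin{proof}
Take a graph from Theorem~\ref{t1}. Given two disjoint subgraphs of minimum degree
at least $d/2$, any cut with the fewest edges among those separating them would be
an internal partition. Each recolouring reduces the number of edges whose ends have
different colours, so the process stops. If both colours survived, the colour
classes would form an internal partition.
\end{proof}

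\begin{remark}
Our graph on $n$ vertices has only $O(\log n)$ vertices of rigid type, but the
argument depends on them entirely. If a single type is allowed to lose its
rigidity, namely the foot $F$ of the second ladder of block $m$, then there is a
non-constant stable state. Give block $m$ the values $(-1,-1,-1,-1,1)$ and its
first ladder the value $-1$. In its second ladder set $x(B_t)=x(N_t)=-1$ and
$x(F)=0$, and set $x=1$ everywhere else. This illustrates why results allowing a
few exceptional vertices, such as that of~\cite{ACKK}, cannot in general be made
exact.
\end{remark}

We have made no attempt to optimize the constants, and the value of $d_0$ given by
the proof is enormous. The conjecture is true for $d=3$, $4$ and $6$, and our
argument says nothing about other small degrees, such as $d=5$. It would be
interesting to know the least degree for which it fails.

\end{document}
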